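\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\jj}{\mathfrak j}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\wt}{\widetilde}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[Non-normal surface singularities]
{Non-normal Surface Singularities of Bounded, Tame and Wild
Cohen--Macaulay Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete two-dimensional Cohen--Macaulay local algebra
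over an uncountable algebraically closed field of characteristic zero,
and assume that $R$ is not normal. We determine the Cohen--Macaulay
representation type of $R$. The ring is wild unless it has only nodes
in codimension one and its normalization, with the conductor as
boundary, is log canonical. When these two conditions hold it is tame,
and it has bounded type exactly when some component of the
normalization is purely log terminal. In particular, the only tame
non-normal Gorenstein surface singularities are A$_\infty$, D$_\infty$
and the degenerate cusps.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Fix an uncountable algebraically closed field $k$ of characteristic
zero. The symbol $(R,\m)$ always stands for a complete two-dimensional
Cohen--Macaulay local $k$-algebra with residue field $k$. We abbreviate
``maximal Cohen--Macaulay'' to MCM and write $\e(M)$ for the
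multiplicity of $M$. The ring $R$ has \emph{bounded} Cohen--Macaulay
(CM) type if $\e(M)$ is bounded as $M$ ranges over the indecomposable
MCM modules. Roughly speaking, $R$ is \emph{tame} if these modules
depend on at most one continuous parameter, and \emph{wild} if
classifying them includes classifying pairs of matrices up to
simultaneous conjugation. Precise definitions are in \S1.

For isolated singularities bounded and finite CM type coincide
\cite[Chapter 6]{Yos}, and in dimension two they characterize the
quotient singularities \cite{Her,Aus,Esn}. Kahn \cite{Kahn} and Drozd,
Greuel and Kashuba \cite{DGK} proved that the simple elliptic and cusp
singularities and their quotients are tame. A two-dimensional
Cohen--Macaulay ring is an isolated singularity exactly when it is
normal, so bounded infinite type occurs only among the non-normal
rings. Leuschke and Wiegand \cite{LW} found all hypersurfaces of bounded
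infinite type. In dimension two there are just two, the singularities
A$_\infty$ and D$_\infty$ of \cite{BGS}, with equations $xy$ and
$z^2+xy^2$.

The main work on general non-normal surfaces is the memoir of Burban and
Drozd \cite{BD}. They described MCM modules by gluing data on the
normalization, proved that degenerate cusps are tame, and found new
rings with only countably many indecomposables. Wildness is known in
special situations, such as hypersurfaces of multiplicity at least four
\cite{CL} and cones over projective curves \cite{DG,FP}. Here we
determine the type of every non-normal $R$.

To state the result we need some terminology. Suppose $R$ is reduced,
with normalization $\wt R=R_1\times\dots\times R_n$. We say $R$ is
\emph{demi-normal} if $R_\p$ is regular or a node for each prime $\p$ of
height one. A \emph{node} is a ring $R_\p$ that contains the Jacobson
radical $J$ of $\wt R_\p$ and for which $\wt R_\p/J$ has dimension two
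over the residue field of $R_\p$. Let $C_i\subset\Spec R_i$ be the
reduced curve defined by the conductor. We say $R$ is \emph{of semi-log
canonical type} if it is demi-normal and, for each $i$,
\begin{enumerate}
\item[({\bf s1})] $R_i\cong k[[x,y]]^{G_i}$ for a finite group $G_i$
acting without pseudo-reflections; and
\item[({\bf s2})] the preimage of $C_i$ in $\Spec k[[x,y]]$ is a smooth
curve or an ordinary double point.
\end{enumerate}
We call $R_i$ an \emph{end} if this preimage is smooth. In the language
of \cite[Chapter 4]{KM}, ({\bf s1}) and ({\bf s2}) say that the pair
$(\Spec R_i,C_i)$ is log canonical, and the ends are the purely log
terminal pairs. We do not require $R$ to be $\mathbb Q$-Gorenstein.

\begin{thm}\label{main}
Assume that $R$ is not normal.
\begin{enumerate}
\item $R$ is tame if and only if it is of semi-log canonical type.
Otherwise $R$ is wild.
\item $R$ has bounded CM type if and only if it is of semi-log canonical
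type and has an end.
\end{enumerate}
\end{thm}

The heart of the theorem is the wildness assertion. In \S1 we recall why
triples of flags in a vector space form a wild problem. In \S2 we find
such triples whenever $R$ is not demi-normal. In \S3 we show that gluing
along a curve of nodes can be made to record an arbitrary flag, and we
use this to obtain wildness when ({\bf s1}) or ({\bf s2}) fails. In \S4
we cover the remaining rings by chains and cycles of planes. For the
cycles we quote the tameness theorem of \cite{BD}; the rings with an end
are closely related to the countable examples of that memoir. The
description of modules by gluing, used throughout, is also taken from
\cite{BD}.

\section{Families of modules}

\subsection*{Tame and wild}

Let $\Lambda$ be a $k$-algebra. A \emph{$\Lambda$-family} over $R$
consists of a MCM module $N$, an $R$-module $N'$ with no non-zero
submodule of finite length, and an element of
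$\Hom_R(N,N')\otimes_k\Lambda$. To a finite-dimensional
$\Lambda$-module $W$ it assigns the module
$$M(W)=\ker(N\otimes_kW\to N'\otimes_kW).$$
By the depth lemma $M(W)$ is MCM or zero. It is a $k$-linear functor
of $W$.

We call $R$ \emph{wild} if there is a $k\langle a,b\rangle$-family that
takes indecomposable modules to indecomposable modules and
non-isomorphic modules to non-isomorphic modules. Some authors also
require the functor to be exact. The functors we construct are exact on
the punctured spectrum, and we claim no more.

We call $R$ \emph{tame} if there are countably many
$k[T,T^{-1}]$-families $M_i$ such that each indecomposable MCM module is
a direct summand of some $M_i(k_\lambda)$. Here $\lambda\in k^\times$,
and $k_\lambda$ is the one-dimensional module on which $T$ acts as
$\lambda$. Constant families are allowed.

\begin{lemma}\label{exclusive}
No ring is both tame and wild.
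\end{lemma}

\begin{proof}
Suppose $R$ is both, with families $M_i$ and $M$. We may take each $N'$
finitely generated. Write $R$ as a quotient of a power series ring. The
ring and all the families are described by countably many power series,
whose coefficients lie in a countable subfield $k_0$. An automorphism
$\sigma$ of $k$ over $k_0$ acts on $R$, and twisting by it carries
$M(W)$ to $M(W^\sigma)$, and similarly for the $M_i$.

Let $W$ be the one-dimensional module on which $a,b$ act by scalars
$\alpha,\beta$ algebraically independent over $k_0$. Then $M(W)$ is a
summand of some $M_i(k_\lambda)$. The pair $(\alpha,\beta)$ has an
infinite orbit under the automorphisms of $k$ over $k_0(\lambda)$. Hence
$M_i(k_\lambda)$ has infinitely many non-isomorphic indecomposable
summands, contrary to the Krull--Schmidt theorem.
\end{proof}

From now on $\Lambda=k\langle a,b\rangle$, and $W,W'$ are
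finite-dimensional $\Lambda$-modules.

\begin{lemma}\label{criterion}
Let $M$ be a $\Lambda$-family. Suppose each $R$-homomorphism
$\phi\colon M(W)\to M(W')$ determines a $\Lambda$-homomorphism
$\rho(\phi)\colon W\to W'$, compatibly with sums, composition and
identities. Suppose also that $\rho(\phi)\ne0$ whenever $\phi$ is a
non-zero idempotent. Then $R$ is wild.
\end{lemma}

\begin{proof}
The rule $\rho$ takes isomorphisms to isomorphisms. If $W$ is
indecomposable, then $M(W)\neq0$ because $\rho(1)=1$. For an idempotent
endomorphism $\phi$ of $M(W)$, either $\rho(\phi)=0$ or
$\rho(1-\phi)=0$, so $\phi$ is $0$ or $1$.
\end{proof}

\subsection*{Three flags}

Define three invertible $4\times4$ matrices over $\Lambda$:
$$u_1=1,\qquad
u_2=\begin{pmatrix}0&0&0&1\\0&0&1&0\\0&1&0&0\\1&0&0&0\end{pmatrix},\qquad
u_3=\begin{pmatrix}1&0&0&0\\1&1&0&0\\1&a&1&0\\1&b&0&1\end{pmatrix}.$$
The \emph{standard flag} in $W^4$ has $j$th member $W^j\oplus0$. (This
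means $0$ for $j\le0$ and $W^4$ for $j\ge4$.) Let $\Phi_i$ be its image
under $u_i$, and put $\gamma_i=u_i\diag(1,t,t^2,t^3)$. The following is
a form of the classical wildness of three flags.

\begin{lemma}\label{flags}
\begin{enumerate}
\item A $k$-linear map $W^4\to W'^4$ preserving $\Phi_1,\Phi_2,\Phi_3$
has the form $\diag(\rho,\rho,\rho,\rho)$ with $\rho$ a
$\Lambda$-homomorphism.
\item Let $\psi\colon W^4((t))\to W'^4((t))$ be $k((t))$-linear, and
suppose it carries $\gamma_iW^4[[t]]$ into $\gamma_iW'^4[[t]]$ for
$i=1,2,3$. Then $\psi$ has entries in $k[[t]]$, and its reduction modulo
$t$ has the form in {\rm(1)}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first two flags force the map to be diagonal. The first member
of $\Phi_3$ forces the diagonal entries to be equal, say to $\rho$. The
second member consists of the vectors $(w,w+v,w+av,w+bv)$. Taking $w=0$
gives $\rho a=a\rho$ and $\rho b=b\rho$.

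(2) The first two lattices show that the $(i,j)$ block of $\psi$ is
divisible by both $t^{i-j}$ and $t^{j-i}$, so it is integral. The $j$th
member of $\Phi_i$ is the reduction modulo $t$ of
$W^4[[t]]\cap t^{1-j}\gamma_iW^4[[t]]$. Hence (1) applies.
\end{proof}

\section{Codimension at most one}

Our goal in this section is the following result.

\begin{thm}\label{deminormal}
If $R$ is not demi-normal, then $R$ is wild.
\end{thm}

\subsection*{Non-reduced rings}

\begin{prop}\label{nonreduced}
If $R$ is not reduced, then $R$ is wild.
\end{prop}

\begin{proof}
Since $R$ is Cohen--Macaulay, it has a minimal prime $\q$ such that
$R_\q$ is not a field. The normalization $P$ of $R/\q$ is a local domain
and a MCM $R$-module, and $\Ext^1_R(P,P)_\q\ne0$. Choose an extension
$0\to P\to E\xrightarrow{\pi}P\to0$ that does not split at $\q$. Let
$x,y$ be a system of parameters of $R$. Put $\psi=x^2+xy\,a+y^2b$ and
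$$M(W)=\{(z,v)\in(E\oplus P)\otimes W\mid\pi(z)=\psi v\}.$$
There is an exact sequence $0\to P\otimes W\to M(W)\to P\otimes W\to0$.

The determinant of $\psi$ on $P\otimes W$ is a non-zero form in $x,y$,
so $M(W)_\q\cong E_\q\otimes W$. The submodule $P\otimes W$ consists of
the elements that land in the socle of $M(W)_\q$. Thus each homomorphism
$\phi\colon M(W)\to M(W')$ induces maps $g_1$ on the submodules and
$g_2$ on the quotients. Both are matrices over $P$.

Choose $w\in\q$ with $wE_\q\ne0$. At $\q$, multiplication by $w$ maps
the quotient to the submodule by a non-zero scalar multiple of $\psi$.
Therefore $g_1\psi=\psi g_2$, that is,
$$x^2(g_1-g_2)+xy(g_1a-ag_2)+y^2(g_1b-bg_2)=0.$$
Parameters are analytically independent. So $g_1$ and $g_2$ have the
same reduction $\rho(\phi)$ modulo the maximal ideal of $P$, and this
reduction is $\Lambda$-linear. If $\phi$ is idempotent and
$\rho(\phi)=0$, then $g_1=g_2=0$, and hence $\phi=\phi^2=0$. Apply
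Lemma~\ref{criterion}.
\end{proof}

\subsection*{Notation and assumptions}

Assume from now on that $R$ is reduced. We will use the following
observation several times. Let $N$ be a MCM $R$-module that is a module
over an $R$-subalgebra $R'$ of a product of some of the $R_i$. Suppose
$M(W)\subseteq N\otimes W$ generates $N\otimes W$ over $R'$ at every
prime of height one, for all $W$. Then
\begin{equation}\label{extend}
\Hom_R(M(W),M(W'))\subseteq\Hom_{R'}(N\otimes W,N\otimes W').
\end{equation}
Indeed, a homomorphism extends over the total quotient ring, and a MCM
module is the intersection of its localizations at the primes of height
one.

For the rest of this section fix a prime $\p$ of height one. Put
$A=R_\p$ and $D=\wt R_\p$, let $J$ be the Jacobson radical of $D$, and
put $L=D/J$. The residue field of $A$ is $K=k((t))$, where $O=k[[t]]$ is
the normalization of $R/\p$. A bar denotes reduction modulo $J$. Let
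$R^\circ\subseteq D$ be the product of those $R_i$ that survive at $\p$.
The ring $A$ is regular or a node exactly when $J\subseteq A$ and
$\dim_KL\le2$. So the next two propositions complete the proof of
Theorem~\ref{deminormal}.

\subsection*{Cusps and tangencies}

\begin{prop}\label{cusp}
If $J\not\subseteq A$, then $R$ is wild.
\end{prop}

\begin{proof}
We have $\p A+J^2\neq J$. Otherwise $J^i\subseteq\p A+J^{i+1}$ for all
$i\ge1$, and then $J\subseteq A$, since $A$ contains a power of $J$.
Choose a non-zero $K$-linear map $J/(\p A+J^2)\to K$. It extends to an
$A$-linear map $\partial$ from the local ring $A+J$ to $K$ that vanishes
on $A$, and
$\partial(xy)=\bar x\,\partial y+\bar y\,\partial x$.

Put $R^+=R^\circ\cap(A+J)$. This is a finite $R$-algebra, and it is MCM
because it is the kernel of $R^\circ\to D/(A+J)$. Its reduction modulo
$J$ lies in $O$, and $\partial(R^+)\subseteq t^{-c}O$ for some $c$. Put
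$\ell=c+7$, $\theta_1=\gamma_2^{-1}\gamma_1$ and
$\theta_2=\gamma_3^{-1}\gamma_2$, and define
$$\Theta=\begin{pmatrix}0&0&0\\\theta_1&0&0\\0&\theta_2&0\end{pmatrix},
\qquad
M(W)=\{x\in(R^+)^{12}\otimes W\mid\partial x=t^{-\ell}\Theta\bar x\}.$$
After localizing at $\p$, the value $\bar x$ can be prescribed
arbitrarily. By (\ref{extend}), a homomorphism
$\phi\colon M(W)\to M(W')$ is therefore a matrix over $R^+$, and it
satisfies $\partial\phi=t^{-\ell}(\Theta\bar\phi-\bar\phi\Theta)$. Hence
$\Theta\bar\phi\equiv\bar\phi\Theta\pmod{t^7}$.

Write $\bar\phi=(\phi_{ij})$ in $3\times3$ block form. The matrices
$t^3\theta_i^{-1}$ are integral. Comparing the blocks in positions
$(1,1)$, $(1,2)$, $(3,3)$, $(2,1)$ and $(3,2)$ gives, modulo $t^4$,
$$\phi_{12}\equiv\phi_{13}\equiv\phi_{23}\equiv0,\qquad
\theta_1^{-1}\phi_{22}\theta_1\equiv\phi_{11},\qquad
\theta_2\phi_{22}\theta_2^{-1}\equiv\phi_{33}.$$
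Put $\psi=\gamma_2\phi_{22}\gamma_2^{-1}$. Then
$\gamma_i^{-1}\psi\gamma_i\equiv\phi_{ii}$ is integral for $i=1,2,3$. By
Lemma~\ref{flags}(2), the reduction of $\psi$ is given by a
$\Lambda$-homomorphism $\rho(\phi)$. Since $\bar\phi$ is block
triangular modulo $t^4$, the rule $\rho$ respects composition.

For an endomorphism $\phi$, the trace of $\bar\phi$ is congruent modulo
$t$ to $12$ times the trace of $\rho(\phi)$. So an idempotent $\phi$
with $\rho(\phi)=0$ has rank zero over the local ring $A+J$, and is
zero. Lemma~\ref{criterion} applies.
\end{proof}

\subsection*{Three or more sheets}

\begin{prop}\label{sheets}
If $\dim_KL\ge3$, then $R$ is wild.
\end{prop}

\begin{proof}
Let $K'=k((s))$ be the splitting field of $L$ over $K$, with $t$ a power
of $s$, and put $O'=k[[s]]$. The Galois group $\Gamma$ of $K'/K$ acts
faithfully on the set $\Omega$ of $K$-algebra maps $L\to K'$, and
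$|\Omega|\ge3$. Choose a surjection $i\colon\Omega\to\{1,2,3\}$ and an
injection $\nu\colon\Omega\to\mathbb Z$.

The $O$-module $\End_O(O')$ is finitely generated, and
$\End_K(K')=\bigoplus_{g\in\Gamma}K'g$. So there is a number $c$ such
that, whenever $\sum a_gg$ carries $O'$ into $O'$, all $a_g$ lie in
$s^{-c}O'$. Put $\ell=c+7$.

Let $E=K'\otimes_KL=\prod_\Omega K'$. The subring $\prod_\Omega O'$ is
free over the integral closure $O_L$ of $O$ in $L$. Choose an
isomorphism $O_L^r\cong(\prod_\Omega O')^4$, and use it to identify
$L^r$ with $E^4$. Let $\gamma$ act on the $\omega$-component of
$E^4\otimes W$ by $s^{\nu(\omega)\ell}\gamma_{i(\omega)}$, where
$\gamma_i$ is formed with $s$ in place of $t$. Define
$$M(W)=\{x\in(R^\circ)^r\otimes W\mid\gamma\bar x\in K'^4\otimes W\},$$
where $K'=K'\otimes1\subset E$.

Since $K'$ spans $E$ over $L$, (\ref{extend}) shows that a homomorphism
$\phi\colon M(W)\to M(W')$ is a matrix over $R^\circ$. The map
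$\psi=\gamma\bar\phi\gamma^{-1}$ is obtained by extension of scalars
from a $K$-linear map $K'^4\otimes W\to K'^4\otimes W'$. Write this map
as $\sum_g\psi_gg$, with $\psi_g$ a matrix over $K'$.

Now $\psi$ preserves the lattice $\prod\mathcal L_\omega$, where
$\mathcal L_\omega=s^{\nu(\omega)\ell}\gamma_{i(\omega)}W^4[[s]]$. It
maps the $\omega$-component to the $\omega'$-component by
$\sum_{g\omega=\omega'}\psi_gg$. The lattice $\mathcal L_\omega$ lies
between $s^{\nu(\omega)\ell+3}W^4[[s]]$ and
$s^{\nu(\omega)\ell}W^4[[s]]$. It follows that $\psi_g$ is divisible by
$s^{(\nu(g\omega)-\nu(\omega))\ell-c-3}$ for every $\omega$.

If $g\ne1$ we can choose $\omega$ with $\nu(g\omega)>\nu(\omega)$, so
$\psi_g$ is divisible by $s^4$. Such a term $\psi_gg$, with $g$ fixing
$\omega$, preserves $\mathcal L_\omega$. Therefore $\psi_1$ preserves
every $\mathcal L_\omega$. By Lemma~\ref{flags}(2), $\psi_1$ is
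integral, and its reduction is given by a $\Lambda$-homomorphism
$\rho(\phi)$. This is also the map that $\psi$ induces on
$W^4[[s]]/sW^4[[s]]$, so $\rho$ respects composition.

If $\rho(\phi)=0$, then $\psi$ raises the $s$-adic order of every
vector. When $\phi$ is idempotent this forces $\bar\phi=0$, and hence
$\phi=0$. Apply Lemma~\ref{criterion}.
\end{proof}

\section{The closed point}

In this section and the next, $R$ is demi-normal but not normal. Since
$\Spec R$ is connected in codimension one \cite{Har}, each $C_i$ is
non-empty. A \emph{branch} is an irreducible component $c$ of some
$C_i$. Let $K_c$ be its function field, $K_B$ the product of all the
$K_c$, and $O_B$ the product of their valuation rings. A bar now denotes
restriction to $K_B$.

Over each singular prime of height one, the ring $L$ of \S2 is a
quadratic \'etale $K$-algebra. Its non-trivial automorphisms together
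define an involution $\tau$ of $K_B$, and
$$R=\{x\in\wt R\mid\tau\bar x=\bar x\}.$$
The involution may exchange two branches, or carry a branch to itself.

\begin{thm}\label{notlc}
If some $R_i$ fails {\rm({\bf s1})} or {\rm({\bf s2})}, then $R$ is
wild.
\end{thm}

We may assume $i=1$.

\subsection*{Flags along the conductor}

Let $S$ be a normal local domain, finite and Galois over $R_1$ with
group $G$, and \'etale in codimension one. Let $\Omega$ be the set of
components of the reduced curve in $\Spec S$ lying over $C_1$. Let
$\wt O$ be the normalization of the ring of this curve, $\jj$ its
Jacobson radical, and $\wt K$ its total quotient ring. Suppose we are
given the following data.
\begin{enumerate}
\item[(a)] A MCM $S$-module $F$ with a compatible $G$-action, a
representation $V$ of $G$, and an equivariant isomorphism
$F\otimes_S\wt K\cong\wt K\otimes_kV$ under which $\End_S(F)$ maps into
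$\wt O\otimes\End(V)$.
\item[(b)] For each $\omega\in\Omega$, a chain of subspaces $V^\omega_j$
of $V$, with $gV_j^\omega=V_j^{g\omega}$ for $g\in G$.
\item[(c)] A $G$-invariant unit $\gamma$ of
$\wt O\otimes\End(V)\otimes\Lambda$.
\end{enumerate}

\begin{lemma}\label{glue}
There is a $\Lambda$-family $M$ over $R$ with the following property.
Each homomorphism $\phi\colon M(W)\to M(W')$ induces an equivariant
$S$-homomorphism $\phi'\colon F\otimes W\to F\otimes W'$, compatibly
with sums, composition and identities, such that
\begin{enumerate}
\item on the component $\omega$, the map $\gamma^{-1}\phi'\gamma$
carries $V_j^\omega\otimes W$ into $V_j^\omega\otimes W'$ modulo
$\jj^2$, for all $\omega$ and $j$; and
\item if $\phi$ is idempotent and $\phi'=0$, then $\phi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=\dim V$, and put
$N=F^G\times R_2^r\times\dots\times R_n^r$. By Galois descent in
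codimension one, $R_1$-homomorphisms between copies of $F^G$ are the
same as equivariant $S$-homomorphisms between copies of $F$. Likewise
the subspaces in (b) descend to a chain of subspaces of $N\otimes K_c$
for each branch $c$ of $C_1$, and $\gamma$ descends. We extend $\gamma$
by the identity on the other branches.

Choose a basis $f_1,\dots,f_r$ of $N\otimes K_B$ such that, on each
branch of $C_1$, every member of the chain is spanned by an initial
segment of the basis. Let $\varpi\in O_B$ be the image of an element of
$\m$ that vanishes identically on no branch. Then $\tau\varpi=\varpi$.
For a large integer $\ell$, define a $\tau$-semilinear involution
$\theta$ of $N\otimes K_B$ by
$$\theta(f_j)=\varpi^{(r+1-2j)\ell}f_{r+1-j},$$
and put
$$M(W)=\{x\in N\otimes W\mid
\theta\gamma^{-1}\bar x=\gamma^{-1}\bar x\}.$$
This is a $\Lambda$-family, because $\theta$ is $R$-linear. The fixed
vectors of $\theta$ span $N\otimes K_B$. By (\ref{extend}), a
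homomorphism $\phi$ extends to an $\wt R$-linear map
$N\otimes W\to N\otimes W'$, and $\psi=\gamma^{-1}\bar\phi\gamma$
commutes with $\theta$. Let $\phi'$ correspond to the component of
$\phi$ over $R_1$.

Write $\psi=(\psi_{ij})$ in the basis $f_j$. Since $\End_{\wt R}(N)$ is
finitely generated, there is a number $d$, independent of $\ell$, $W$
and $W'$, such that all $\varpi^d\psi_{ij}$ have entries in $O_B$. The
equation $\theta\psi=\psi\theta$ reads
$$\tau(\psi_{ij})=\varpi^{2(i-j)\ell}\,\psi_{r+1-i,\,r+1-j}.$$
So $\psi_{ij}$ is divisible by $\varpi^{2\ell-d}$ whenever $i>j$. Thus
$\psi$ is the sum of a map preserving the chains and a map which, for
$\ell$ large, has entries in $\jj^2$ with respect to a basis of $V$.
This proves (1).

An idempotent $\phi$ has a constant rank on each $R_i$. Since $\psi$
commutes with $\theta$, the ranks agree on any two components that are
glued along a branch. Connectedness in codimension one gives (2).
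\end{proof}

\subsection*{Quotient singularities}

\begin{prop}\label{quotient}
If $R_1$ satisfies {\rm({\bf s1})} but not {\rm({\bf s2})}, then $R$ is
wild.
\end{prop}

\begin{proof}
Take $S=k[[x,y]]$ and $G=G_1$. Let $\mathfrak n\subseteq\jj$ be the
image of the maximal ideal of $S$, and put
$P=\jj/(\mathfrak n+\jj^2)$. If $P=0$, then $\mathfrak n=\jj$, as at the
start of the proof of Proposition~\ref{cusp}. If in addition
$|\Omega|\le2$, the curve is smooth or an ordinary double point. So
there are two cases to consider.

In both we apply Lemma~\ref{glue} with $F=S\otimes V$. We write $\phi_0$
for the constant term of $\phi'$; it is $G$-equivariant. We will define
$\rho(\phi)$ from the diagonal blocks of $\phi_0$, in such a way that
$\rho(\phi)=0$ forces $\phi_0$ to be nilpotent. For an idempotent $\phi$
this gives $\phi'=0$, and hence $\phi=0$, so Lemma~\ref{criterion} will
apply.

\medskip\noindent\emph{Case 1: $|\Omega|\ge3$.}
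Let $H$ be the group of permutations of $\Omega$ induced by $G$. Choose
a surjection $i\colon\Omega\to\{1,2,3\}$ and an injection
$\nu\colon\Omega\to\mathbb Z$. Put $V=\bigoplus_{h\in H}V_h$, where each
$V_h$ is $k^4$ and $G$ permutes the summands by left multiplication. Let
$V_j^\omega$ be the sum over $h$ of the members of index
$j-5\nu(h^{-1}\omega)$ of the standard flags of the $V_h$. On the
component $\omega$, let $\gamma$ act on $V_h$ by $u_{i(h^{-1}\omega)}$.
These data are equivariant.

The map $\phi_0$ is determined by its blocks
$\phi_h\colon V_1\otimes W\to V_h\otimes W'$. If $h\ne1$, choose
$\omega$ with $\nu(h^{-1}\omega)>\nu(\omega)$, and take
$j=5\nu(\omega)+4$. Then $V_j^\omega$ contains $V_1$ and has zero
projection to $V_h$, so $\phi_h=0$ by Lemma~\ref{glue}(1). The remaining
block $\phi_1$ preserves $\Phi_1$, $\Phi_2$ and $\Phi_3$. Now
Lemma~\ref{flags}(1) provides $\rho(\phi)$.

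\medskip\noindent\emph{Case 2: $P\ne0$.}
Let $U_1$ be the trivial representation. Choose successively irreducible
representations $U_2,U_3$ and non-zero invariants
$\vartheta_i\in P\otimes\Hom(U_i,U_{i+1})$ for $i=1,2$. Lift each
$\vartheta_i$ to an invariant of $\jj\otimes\Hom(U_i,U_{i+1})$. Put
$V_i=U_i\otimes k^4$ and $V=V_1\oplus V_2\oplus V_3$. Let
$\Theta\in\jj\otimes\End(V)$ have the lift of $\vartheta_i\otimes1$ as
its block $V_i\to V_{i+1}$, for $i=1,2$, and all other blocks zero.

For every $\omega$ take the chain $V_1\subset V_1\oplus V_2\subset V$,
refined by the standard flag on each of the three quotients. Put
$\gamma=(1+\Theta)\diag(u_1,u_2,u_3)$, and write
$\phi'=\phi_0+\phi_+$ with $\phi_+$ vanishing at the origin. Then
$$(1+\Theta)^{-1}\phi'(1+\Theta)\equiv
\phi_0+\phi_++\phi_0\Theta-\Theta\phi_0\pmod{\jj^2}.$$
Working modulo $\jj$, we see from Lemma~\ref{glue}(1) that $\phi_0$ is
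block upper triangular. By Schur's lemma its diagonal blocks are
$1\otimes\rho_i$, and $\rho_i$ preserves $\Phi_i$.

The block $V_i\to V_{i+1}$ of the displayed map vanishes modulo $\jj^2$.
Passing to $P$ kills $\phi_+$ and leaves
$\vartheta_i\otimes(\rho_{i+1}-\rho_i)=0$. Hence $\rho_1=\rho_2=\rho_3$,
and Lemma~\ref{flags}(1) again provides $\rho(\phi)$.
\end{proof}

\subsection*{Other components}

When $R_1$ is not a quotient singularity we use vector bundles on a
resolution, an idea going back to \cite{Kahn}. The minimal cycle in the
proof is in the spirit of Laufer \cite{Lau}.

\begin{prop}\label{nonquotient}
If $R_1$ does not satisfy {\rm({\bf s1})}, then $R$ is wild.
\end{prop}

\begin{proof}
We first find a cyclic cover $S$ of $R_1$, \'etale in codimension one,
that is not a rational singularity. If $R_1$ is not rational, take
$S=R_1$. Otherwise $R_1$ has finite class group \cite[(17.1)]{Lip69},
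and we let $S$ be its index-one cover, which is Gorenstein. If $S$ were
rational it would be canonical, and $R_1$ would be log terminal and
hence a quotient singularity \cite[(4.18), (5.21)]{KM}.

Let $G$ be the Galois group, and let $Y\to\Spec S$ be the minimal
resolution, with reduced exceptional curve $E$. The curve $E$ is
connected. We have $H^1(Y,\cO_Y)\ne0$, while $H^1_E(Y,\cO_Y)=0$ by the
Grauert--Riemenschneider vanishing theorem and duality
\cite[\S2]{Lip78}.

By the theorem on formal functions there is an effective exceptional
cycle $Z$ with $H^1(\cO_Z)\ne0$. Choose $Z$ minimal. We claim that
$H^0(\cO_Z)=k$. If not, this finite-dimensional algebra has a
zero-divisor $f\ne0$. Then $f\cO_Z$ is isomorphic to the structure sheaf
of a smaller cycle. So is the quotient of $\cO_Z/f\cO_Z$ by its largest
subsheaf of finite length. Both $f\cO_Z$ and $\cO_Z/f\cO_Z$ therefore
have vanishing $H^1$, and so does $\cO_Z$, a contradiction.

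Since $Y/G$ is projective over $R_1$ with fibers of dimension at most
one, $Y$ is the union of two $G$-stable affine open sets $Y_1,Y_2$. The
map $\cO_Y(Y_1\cap Y_2)\to H^1(\cO_Z)$ is surjective and $G$ is cyclic.
So some eigenvector $\xi\in\cO_Y(Y_1\cap Y_2)$ has non-zero class in
$H^1(\cO_Z)$.

For a nilpotent operator $\eta$ on a vector space $X$, let $\cF(X,\eta)$
be the bundle on $Y$ with transition matrix $\exp(\xi\eta)$. We claim
\begin{equation}\label{sections}
H^0(Z,\cF(X,\eta)|_Z)=\ker\eta,
\end{equation}
the sections being constant in each chart. We may assume $X$ has a basis
$v_1,\dots,v_m$ with $\eta v_1=0$ and $\eta v_i=v_{i-1}$. The last
non-zero coordinate of a section, say the $i$th, is a global function on
$Z$, hence a constant $\alpha\ne0$. If $i>1$, the preceding coordinate
exhibits $\alpha\xi$ as a coboundary, which is impossible. This proves
(\ref{sections}).

Now let $V=V_1\oplus V_2\oplus V_3$ with $V_i=k^4$. Let $\eta$ map $V_3$
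to $V_2$ and $V_2$ to $V_1$ by the identity, and kill $V_1$. Let $G$ act
on the $V_i$ by characters chosen so that $\xi\eta$ is invariant. Then
$\cF=\cF(V,\eta)$ is an equivariant bundle, filtered with successive
quotients $V_i\otimes\cO_Y$. Because $H^1_E(Y,\cO_Y)=0$, all sections of
$\cF$ and of $\mathcal End\,\cF$ on $Y\setminus E$ extend to $Y$.
Consequently $F=H^0(Y,\cF)$ is a MCM $S$-module, and
$\End_S(F)=H^0(Y,\mathcal End\,\cF)$.

The map $\Spec\wt O\to\Spec S$ lifts to $Y$. Pull $\cF$ back along this
lift, and split its filtration equivariantly. This gives the isomorphism
required in (a). Take the same chain of subspaces as in Case 2 above,
put $\gamma=\diag(u_1,u_2,u_3)$, and apply Lemma~\ref{glue}.

Let $y\in E$ be the image of a closed point of $\Spec\wt O$. The value
of $\phi'$ at $y$ is block upper triangular, and its $i$th diagonal
block $\rho_i$ preserves $\Phi_i$. The corner block $V_1\to V_3$ is a
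section of a trivial bundle on $E$. It is therefore constant, and so it
is zero. The blocks $V_1\to V_2$ and $V_2\to V_3$ then become sections
of trivial bundles on $E$, and vanish for the same reason. Thus $\phi'$
preserves the filtration all along $E$, and its diagonal blocks are the
constants $\rho_i$.

Apply (\ref{sections}) to $X=\Hom(V\otimes W,V\otimes W')$, with the
operator given by the commutator with $\eta$. It shows that $\phi'|_Z$
is a constant matrix commuting with $\eta$. Hence
$\rho_1=\rho_2=\rho_3$, and Lemma~\ref{flags}(1) provides $\rho(\phi)$.
If $\phi$ is idempotent and $\rho(\phi)=0$, then $\phi'$ has rank zero
at $y$. So $\phi'=0$ and $\phi=0$. Apply Lemma~\ref{criterion}.
\end{proof}

This completes the proof of Theorem~\ref{notlc}.

\section{Chains and cycles of planes}

A \emph{plane} is a ring $k[[x,y]]$ together with its two axes. Suppose
we take finitely many planes and identify some of their axes in pairs,
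by $k$-algebra isomorphisms. The ring of functions that agree on
identified axes is a product of local rings, each of them a
\emph{chain} or a \emph{cycle} of planes. We can choose a common
coordinate on each pair of identified axes, since substitutions
$x\mapsto f(x)$, $y\mapsto g(y)$ are automorphisms of a plane. So these
rings depend only on the number of planes. A cycle of $q\ge4$ planes is
$$k[[x_1,\dots,x_q]]/(x_ix_j\mid i-j\not\equiv0,\pm1\bmod q).$$

\subsection*{Cycles}

These rings are degenerate cusps. We use the following case of the
classification in \cite{BD}.

\begin{thm}[Burban--Drozd]\label{BD}
A cycle of $q\ge4$ planes is tame. Its indecomposable MCM modules are
obtained from free modules on the planes by gluing matrices in string or
band normal form. These depend on countably many discrete data and, for
bands, on the eigenvalue $\lambda\in k^\times$ of one Jordan block.
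\end{thm}

\subsection*{Chains}

The next lemma also follows from the methods of \cite{BD}. A direct
proof is short.

\begin{lemma}\label{chain}
A chain of planes has only countably many indecomposable MCM modules,
and each has rank at most one on every plane.
\end{lemma}

\begin{proof}
Let $M$ be a MCM module over the chain $P_1,\dots,P_q$. The reflexive
hull $M_i$ of its restriction to $P_i$ is free. Let $K=k((t))$ be the
function field of the axis shared by $P_i$ and $P_{i+1}$. The image of
$M$ spans a $K$-subspace $X_i$ of
$(M_i\otimes K)\oplus(M_{i+1}\otimes K)$ that projects onto both
summands. Checking at the primes of height one shows that $M$ consists
of all elements of $\bigoplus M_i$ whose restrictions lie in the $X_i$.

Split off the intersections of $X_i$ with the two summands, and apply
the theory of elementary divisors to what remains. We obtain bases of
the restrictions of $M_i$ and $M_{i+1}$ to the axis such that $X_i$ has
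a basis of vectors $(v,t^dv')$, $(v,0)$ and $(0,v')$, in which each
basis vector occurs once. Call such a pair of bases \emph{diagonal}, and
label the vectors occurring in the three kinds by $d$, $+\infty$ and
$-\infty$, respectively.

Let $H_i$ be the fiber of $M_i$ at the origin. The conditions ``label
$\ge d$'' define a \emph{right filtration} of $H_i$, and the conditions
``label $\le d$'' define a \emph{left filtration} of $H_{i+1}$. Their
graded pieces with the same finite label are identified.

Suppose $v_1,v_2$ have labels $d_1<d_2$. The substitution
$$v_1\mapsto v_1+\beta v_2,\qquad
v_1'\mapsto v_1'+\beta t^{d_2-d_1}v_2'\qquad(\beta\in k)$$
gives another diagonal pair; the second term on the right is omitted if
$d_2=+\infty$. So does the symmetric substitution for $M_{i+1}$, and so
does a simultaneous constant change of basis within one label. Hence any
bases of $H_i$ and $H_{i+1}$ that are adapted to the two filtrations,
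and correspond on the identified graded pieces, lift to a diagonal pair.

We now choose such bases for all $i$ at once. Going from left to right,
choose a complete flag $B_i$ in each $H_i$. We require $B_{i+1}$ to
refine the left filtration, and to induce the same flags as $B_i$ on the
identified graded pieces. Then go from right to left, starting with a
basis of $H_q$ adapted to $B_q$. A basis of $H_{i+1}$ adapted to
$B_{i+1}$ gives bases of the identified graded pieces of $H_i$, adapted
to the flags induced by $B_i$. Choose such a basis on the piece with
label $+\infty$ as well. Lift each of these vectors, within its step of
the right filtration, to the smallest possible member of $B_i$. The
result is a basis of $H_i$ adapted to both $B_i$ and the right
filtration, and we continue.

Lift these bases to diagonal pairs along the shared axes. On each plane
the lifts agree at the origin, so they extend to a basis of $M_i$. In
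these bases $M$ is a direct sum of modules of rank at most one on each
plane. Each summand is determined by its support and finitely many
integers $d$.
\end{proof}

\subsection*{Covering by planes}

Assume now that $R$ is of semi-log canonical type. Choosing
semi-invariant equations for the components of the curve in ({\bf s2}),
we may put each $R_i$ into one of three forms.
\begin{enumerate}
\item[I.] The curve is $y=0$, and $G_i$ is diagonal. These are the ends.
\item[II.] The curve is $xy=0$, and $G_i$ is diagonal.
\item[III.] The curve is $xy=0$, and $G_i$ consists of monomial matrices,
some of which exchange the axes.
\end{enumerate}
The curve $C_i$ has two branches in form II, and one in the other forms.

\begin{prop}\label{cover}
$R$ is a direct summand, as an $R$-module, of a finite extension $S$
that is a product of chains of planes if $R$ has an end, and a product
of cycles of at least four planes otherwise.
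\end{prop}

\begin{proof}
Let $m$ be a common multiple of the orders of the $G_i$. For each $i$,
adjoin suitable roots of $x$ and $y$, of equal order in form III. We
obtain a plane $P_i$, Galois over $R_i$, in which every axis lying over
a branch has degree exactly $m$ over that branch. Let $\wt S$ be the
product of two copies of $P_i$ for each $R_i$ of form I or II, and one
copy for each $R_i$ of form III. Exactly two axes of $\wt S$ lie over
each branch.

The field $k((t))$ has a unique extension of degree $m$. So $\tau$ lifts
to an involution $\tau'$ of the product of the function fields of these
axes. We can arrange that $\tau'$ carries no axis to itself: if $\tau$
carries a branch to itself, we exchange the two axes over it. Let
$S\subseteq\wt S$ be the ring obtained by gluing along $\tau'$. It
contains $R$.

Define $\pi\colon\wt S\to\wt R$ by averaging over the Galois groups and
over the copies. The restriction of $\pi(f)$ to a branch is
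$\frac1{2m}$ times the sum of the traces of the restrictions of $f$ to
the two axes above it. This operation intertwines $\tau'$ and $\tau$.
Hence $\pi(S)\subseteq R$, and $\pi$ splits the inclusion
$R\subseteq S$.

By connectedness in codimension one, each local factor of $S$ contains a
plane over every $R_i$. A plane has an unglued axis exactly when it lies
over an end. So the factors are all chains if $R$ has an end, and all
cycles otherwise. Finally, a cycle of $q$ planes is the ring of
invariants of a cyclic group of order four acting on a cycle of $4q$
planes, and we may replace it by the latter.
\end{proof}

\begin{cor}\label{tame}
$R$ is tame. If $R$ has an end, then $R$ has bounded CM type.
\end{cor}

\begin{proof}
We use the direct summand argument of Herzog \cite{Her}. An
indecomposable MCM $R$-module $M$ is a direct summand of $\Hom_R(S,M)$.
This is an $S$-module of depth two. By the Krull--Schmidt theorem, $M$
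is a summand of the restriction to $R$ of an indecomposable MCM module
over a factor of $S$. Families over $S$ restrict to families over $R$,
so Theorem~\ref{BD} and Lemma~\ref{chain} show that $R$ is tame. If $R$
has an end, Lemma~\ref{chain} gives $\e(M)\le\e(S)$, both multiplicities
being computed over $R$.
\end{proof}

\begin{prop}\label{unbounded}
If $R$ has no end, then $R$ does not have bounded CM type.
\end{prop}

\begin{proof}
Replace each $R_i$ of form II by $R_i\times R_i$, and each $R_i$ of form
III by the invariants of the diagonal subgroup of $G_i$. We get an
extension $\wt R'$ of $\wt R$ of degree two, \'etale in codimension one,
each of whose factors has two branches. Over each branch of $\wt R$ lie
two branches with the same function field. Lift $\tau$ to an involution
$\tau'$ that carries no branch to itself, and let $R'$ be the ring
obtained by gluing along $\tau'$.

In the notation of \S2, the localization of $R$ at a singular prime of
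height one is the fiber product $D\times_LK$. The localization of $R'$
is the fiber product of \'etale double covers of $D$ and $K$ that agree
over $L$. Hence $R'$ is \'etale of degree two over the punctured
spectrum of $R$.

The factors of $\wt R'$ are glued in cycles; choose one. Take a free
module of rank $q$ on each of its components. Glue these by the identity
matrix along every pair of branches but one, and by an invertible
$q\times q$ Jordan block along the last pair. Call the resulting MCM
$R'$-module $M'$. An endomorphism of $M'$ is given by a matrix on each
component. The constant terms of these matrices are equal and commute
with the Jordan block. Therefore $M'$ is indecomposable.

The evaluation map $\Hom_R(R',M')\to M'$ has an $R'$-linear splitting
after we identify $\Hom_R(R',M')$ with $R'\otimes_RM'$ on the punctured
spectrum by the trace form; under this identification evaluation becomes
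multiplication, which splits because $R'$ is \'etale there. Both modules
have depth two, so $M'$ is a direct summand of $\Hom_R(R',M')$. By the
Krull--Schmidt theorem, $M'$ is a summand of $\Hom_R(R',M)$ for some
indecomposable $R$-summand $M$ of $M'$. Then $2\e(M)\ge\e(M')\ge q$, and
$q$ was arbitrary.
\end{proof}

\section{Summary}

We collect the results in a form that contains Theorem~\ref{main}.

\begin{thm}\label{summary}
Let $R$ be a non-normal complete two-dimensional Cohen--Macaulay local
$k$-algebra with residue field $k$. Exactly one of the following holds.
\begin{enumerate}
\item $R$ is of semi-log canonical type and has an end. Then $R$ is tame
and has bounded but infinite CM type.
\item $R$ is of semi-log canonical type and has no end. Then $R$ is tame
and has unbounded CM type.
\item $R$ is not of semi-log canonical type. Then $R$ is wild, is not
tame, and has unbounded CM type.
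\end{enumerate}
\end{thm}

\begin{proof}
Items (1) and (2) follow from Corollary~\ref{tame} and
Proposition~\ref{unbounded}, together with Auslander's theorem that a
ring of finite CM type is an isolated singularity
\cite[Chapter 4]{Yos}. Item (3) follows from Theorems~\ref{deminormal}
and~\ref{notlc} and Lemma~\ref{exclusive}. The type is unbounded there
because, in each family we constructed, $\e(M(W))$ is proportional to
$\dim W$.
\end{proof}

For Gorenstein rings we obtain the converse of the theorem of Burban and
Drozd on degenerate cusps.

\begin{cor}
Let $R$ be Gorenstein and not normal. Then $R$ is tame if it is
A$_\infty$, D$_\infty$ or a degenerate cusp, and wild in every other
case.
\end{cor}

\begin{proof}
A Gorenstein ring is of semi-log canonical type exactly when it is
semi-log canonical in the sense of \cite{KSB}. By \cite[(4.21)]{KSB},
the non-normal Gorenstein semi-log canonical surface singularities are
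the double normal crossing point, the pinch point and the degenerate
cusps.
\end{proof}

All three cases of Theorem~\ref{summary} already occur when two planes
are glued along a curve. Let $g\in k[[x,y]]$ be a square-free non-unit,
and let $R=k[[x,y,z]]/(z^2-gz)$. Then $R$ has bounded CM type if the
curve $g=0$ is smooth. It is tame of unbounded type if the curve is an
ordinary double point, and it is wild for every other $g$.

Our arguments are confined to dimension two, where kernels and reflexive
hulls produce MCM modules. They use characteristic zero for traces,
averaging and the structure of ramified covers. We make no claim about
normal surfaces, higher dimensions or positive characteristic.

\end{document}
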